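\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ord}{ord}

\title{The Kronheimer--Mrowka concordance invariant and Dehn surgery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kronheimer and Mrowka's invariant $s^\sharp$, defined with singular instantons, agrees for every knot in $S^3$ with Baldwin and Sivek's invariant $\nu^\sharp$, defined with the framed instanton homology of Dehn surgeries. This proves a conjecture of Daemi, Imori, Sato, Scaduto and Taniguchi. We also determine Gong's refinements $s^\sharp_+$ and $s^\sharp_-$ of every knot in terms of its surgeries. It follows that $s^\sharp$ is always zero or odd, and that it can be arbitrarily far from Rasmussen's invariant.

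The main step is a formula, in terms of basic classes, for the singular instanton invariant of a closed surface in a 4-manifold with boundary. The formula also gives adjunction inequalities for the invariant $s^\sharp$ of links.
\end{abstract}

\maketitle

\section{Introduction}

The concordance invariant $s^\sharp$ of Kronheimer and Mrowka \cite{KMras} measures the divisibility of cobordism maps in instanton knot homology with local coefficients. It was modelled on Rasmussen's invariant $s$ \cite{Ras}, but Gong \cite{Gong} found that the two are different: non-trivial algebraic knots of genus $g$ have $s^\sharp=2g-1$. She also extended $s^\sharp$ to links and split it into two summands. In this paper we identify both summands for every knot.

For a link $L$, let $I'(L)$ be the instanton homology $I^\sharp(L;\Gamma)$ over $\qq[[\lambda]]$, modulo torsion, and write $\psi^\sharp$ for the cobordism maps. For the unknot $U$, this module has standard generators $u_+$ and $u_-$.

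\begin{defn}[Gong]\label{defn_s}
Choose a connected embedded cobordism $\Sigma:U\to L$ of even genus in $[0,1]\times S^3$. Let $m_\pm(\Sigma)$ be the exponent of the highest power of $\lambda$ that divides $\psi^\sharp(\Sigma)(u_\pm)$ in $I'(L)$. Then
\[s^\sharp_\pm(L)=g(\Sigma)-m_\pm(\Sigma),\qquad s^\sharp(L)=s^\sharp_+(L)+s^\sharp_-(L).\]
\end{defn}

Gong computed these invariants for links bounding suitable nodal complex curves, and proved \cite[Proposition 1.6]{Gong} that every link satisfies
\begin{equation}\label{eq_gong}
0\le s^\sharp_+(L)-s^\sharp_-(L)\le 2.
\end{equation}
Daemi, Imori, Sato, Scaduto and Taniguchi \cite[Theorem 1.1]{DISST} later showed that, for knots, $s^\sharp=2\tilde s-\tilde\varepsilon$, where $\tilde s$ is a concordance homomorphism and $\tilde\varepsilon\in\{-1,0,1\}$. They also computed $s^\sharp$ for two-bridge knots and positive knots.

Baldwin and Sivek \cite{BS1} defined an invariant $\nu^\sharp$ without using singular connections. Together with a second integer $r_0(K)$, it is characterised by the formula
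\begin{equation}\label{eq_dim}
\dim I^\sharp(S^3_n(K))=r_0(K)+|n-\nu^\sharp(K)|\qquad (n\neq 0)
\end{equation}
for the framed instanton homology of surgeries on $K$. They proved in \cite{BS3} that $\nu^\sharp(K)$ is zero or odd. A knot with $\nu^\sharp(K)=0$ is called \emph{W-shaped} if $\dim I^\sharp(S^3_0(K))=r_0(K)+2$. Otherwise this dimension is $r_0(K)$, and the knot is called \emph{V-shaped}. Our main result is the following.

\begin{thm}\label{thm_main}
For every knot $K\subset S^3$ we have $s^\sharp(K)=\nu^\sharp(K)$. More precisely, with $\nu=\nu^\sharp(K)$,
\[\big(s^\sharp_+(K),s^\sharp_-(K)\big)=\begin{cases}
\left(\frac{\nu+1}{2},\frac{\nu-1}{2}\right)&\text{if $\nu$ is odd,}\\
(0,0)&\text{if $\nu=0$ and $K$ is W-shaped,}\\
(1,-1)&\text{if $\nu=0$ and $K$ is V-shaped.}
\end{cases}\]
\end{thm}

Thus the three values allowed by \eqref{eq_gong} correspond to the three types of knots in Baldwin and Sivek's theory. In particular, the difference $2$ is attained by a knot if and only if there is a V-shaped knot with $\nu^\sharp=0$. We do not decide whether such knots exist.

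Baldwin and Sivek also defined $\tau^\sharp(K)=\lim_{N\to\infty}\nu^\sharp(\#^NK)/2N$ and $\varepsilon^\sharp=2\tau^\sharp-\nu^\sharp$. The first of the following two corollaries is Conjecture 1.6 of \cite{DISST}.

\begin{cor}\label{cor_conj}
For all knots in $S^3$, we have $s^\sharp=\nu^\sharp$, $\tilde s=\tau^\sharp$ and $\tilde\varepsilon=\varepsilon^\sharp$.
\end{cor}

\begin{cor}\label{cor_ras}
For every $N\geq 1$ there is a knot $K$ with $s(K)=2N$ and $|s^\sharp(K)|\le 1$.
\end{cor}

To compare the two theories, we will cap off a Seifert surface inside the trace of a surgery and compute the invariant of the resulting closed surface. This can be done much more generally. Let $Z$ be a 4-manifold with connected boundary and $b_1(Z)=0$, and let $w$ be a line bundle on $Z$. By \cite{BS2}, the non-singular invariants of $Z$ are encoded in finitely many basic classes $\kappa:H_2(Z)\to\zz$, with coefficients $D_{Z,w;\kappa}\in I^\sharp(\partial Z,w)$. A closed connected surface $S\subset Z$, once punctured, has a singular instanton invariant
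\[\Phi(Z,w,S)\in I^\sharp(\partial Z,w)\otimes A,\qquad A=\cc[u^{\pm1},x]/\big(x^2-(u-2+u^{-1})\big).\]
Here $A$ is the instanton homology of the unknot before completion. We write $\sim$ for equality up to a factor $cu^m$, with $c\in\cc^\times$ and $m\in\zz$.

\begin{thm}\label{thm_formula}
For one of the four embeddings $A\subset\cc[t^{\pm1}]$ given by $u=t^{\pm2}$ and $x=\pm(t-t^{-1})$, the following holds for all $Z$, $w$ and $S$ as above. If $S$ has genus $g$, then
\[\Phi(Z,w,S)\sim t^{\,g+w\cdot S}\sum_\kappa D_{Z,w;\kappa}\,(1-t)^{g-\frac12(S\cdot S+\kappa(S))}\,(1+t)^{g-\frac12(S\cdot S-\kappa(S))}.\]
\end{thm}

The closest earlier result is due to Kronheimer \cite{Kro}. He studied the corresponding Laurent polynomials for surfaces in closed 4-manifolds of simple type, and related their order of vanishing to the basic classes. Theorem \ref{thm_formula} is a relative version of that relationship, although our proof does not use the closed case. We begin by cutting along $S^1\times S$ and applying Mu\~noz's computation \cite{Mun}. This idea comes from \cite{Mun2} and its adaptation in \cite{BS2}. It leaves some universal coefficients unknown, and we find them by playing boundary connected sums of a few examples against one another.

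Theorem \ref{thm_formula} has two consequences for links. The first is an adjunction inequality, analogous to the one proved by Hedden and Raoux \cite{HR} in Heegaard Floer homology.

\begin{thm}\label{thm_adj}
Let $Z=B^4\cup W$ be as above, and let $\kappa$ be a basic class of $(Z,w)$. Let $L\subset\partial B^4$ be a link with $l\ge1$ components, and let $F\subset W$ be an embedded cobordism from $L$ to the empty link, with no closed components. Then, regarding $[F]$ as an element of $H_2(Z)$,
\[\chi(F)-l+[F]\cdot[F]+|\kappa([F])|\ \le\ 2\max\{s^\sharp_-(L),\,s^\sharp_+(L)-1\}\ \le\ s^\sharp(L).\]
\end{thm}

The second extends Gong's cobordism inequality \cite[Theorem 1.4]{Gong}, which is recovered by blowing up the double points of an immersed cobordism. Kronheimer and Mrowka \cite{KMras} treated null-homologous surfaces bounding knots in negative definite manifolds. For the analogues for $\tau$ and $s$, see \cite{OS} and \cite{RW}.

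\begin{thm}\label{thm_cob}
Let $F\subset([0,1]\times S^3)\#k\cpbar$ be an embedded cobordism between non-empty links $L_1$ and $L_2$ with $l_1$ and $l_2$ components. Suppose that each component of $F$ meets $L_1$, and write $[F]=\sum d_ie_i$ in terms of the exceptional classes. Then
\[s^\sharp(L_2)-s^\sharp(L_1)\le-\chi(F)+l_1-l_2+\sum_i|d_i|(|d_i|-1).\]
\end{thm}

\section{Background}

All manifolds, links and surfaces are smooth, compact and oriented, and 4-manifolds are connected. We work over $R=\cc[u^{\pm1}]$ and put $\lambda^2=u-2+u^{-1}$. The completion of $R$ at $u=1$ is $\cc[[\lambda]]$, so divisibility by $\lambda$ is measured by the order of vanishing at $u=1$. Replacing $\qq$ by $\cc$ does not affect Definition \ref{defn_s}. The relation $\sim$ is equality up to a unit of $R$.

\subsection{Singular instanton homology}

Let $Y$ be a closed connected 3-manifold with a framed base point, let $L$ be a link in a ball in $Y$, and let $w$ be a Hermitian line bundle on $Y$. Following \cite[Section 4]{KMunknot}, place a Hopf link at the base point, with an arc joining its components, and use the bundle determined by this arc and by $w$. The holonomy along $L$ defines a local system $\Gamma$ of $R$-modules \cite{KMknot,KMras}. We denote the Floer homology by $I^\sharp(Y,L,w;\Gamma)$.

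A cobordism $(W,F,w)$, with a framed arc in $W\setminus F$ joining the base points, induces a map $\psi^\sharp(W,F,w)$. Each instanton is weighted by a power of $u$, given by a curvature integral over $F$. After multiplication by a fixed real power of $u$, the map is defined over $R$. We only use these maps up to $\sim$, so this normalisation and the overall sign play no role.

If $Z$ has connected non-empty boundary, we remove a ball and apply the resulting map to a generator of $I^\sharp(S^3,\emptyset;\Gamma)=R$. This gives an element, which we also write as $\psi^\sharp(Z,F,w)$. It does not depend on the ball or the arc, since the ball can be slid along the arc to the boundary.

We will use the following standard properties. Those quoted from \cite{KMras} do not depend on the claim $s^\sharp=s$ made there, which \cite{Gong} corrected.

\begin{enumerate}
\item[(I1)] \emph{Composition} \cite{KMunknot,KMknot}. The maps are isotopy invariant and respect composition. This includes cobordisms with a further end that carries no link and on which $w$ has odd degree on some surface. Tensoring $w$ with the square of a line bundle does not change the moduli spaces.

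\item[(I2)] \emph{Gradings} \cite{KMunknot,KMknot}. The groups are relatively $\zz/4$-graded, $u$ has degree $0$, and the maps are homogeneous. For a closed surface $S\subset Z$, the degrees of $\psi^\sharp(Z,S,w)$ and $\psi^\sharp(Z,\emptyset,w)$ differ by $\chi(S)+2\,w\cdot S$ modulo $4$. Indeed, $S$ contributes $4\ell+\chi(S)$ to the dimension formula, and the monopole number $\ell$ lies in $\frac12w\cdot S+\zz$; see \cite[Section 2]{KMstr}.

\item[(I3)] \emph{Excision} \cite[Section 5]{KMunknot}. There is an isomorphism
\[I^\sharp(Y,\emptyset,w;\Gamma)\cong I^\sharp(Y,w)\otimes R,\]
where $I^\sharp(Y,w)$ is the framed instanton homology over $\cc$, defined using $Y\#T^3$. There is also an isomorphism
\[I^\sharp(Y_1\#Y_2,L_1\sqcup L_2,w_1\#w_2;\Gamma)\cong I^\sharp(Y_1,L_1,w_1;\Gamma)\otimes_RI^\sharp(Y_2,L_2,w_2;\Gamma)\]
when one factor is free. Both are induced by cobordisms that are products away from the base points. They therefore respect relative gradings, cobordism maps and Donaldson's $\mu$-classes, where two cobordisms are summed along their arcs. See also \cite[Section 3.1]{Gong} and \cite[Section 7]{Sca}.

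\item[(I4)] \emph{The unknot} \cite[Section 4.1]{KMras}. With the product given by the pair of pants, $I^\sharp(S^3,U;\Gamma)$ is the ring $A=R[x]/(x^2-\lambda^2)$. Here $u_+=1$ and $u_-=x$, and their degrees differ by $2$. A disk bounding $U$ gives the element $1$, and a standard punctured torus gives $2x$. Capping off $U$ gives the $R$-linear map with $1\mapsto0$ and $x\mapsto1$.

\item[(I5)] \emph{Local moves} \cite[Proposition 5.2]{KMknot}, \cite[Proposition 3.1]{KMras}. The map of an immersed surface is defined by blowing up its double points and taking the proper transform. A positive twist move or a finger move multiplies the map by $1-u^2$, and a negative twist move leaves it unchanged. Consequently, embedded surfaces that are homotopic relative to the boundary, away from the arc, induce the same map modulo torsion.
\end{enumerate}

We will also use that $s^\sharp$ changes sign when a knot is replaced by its mirror image \cite[Section 3.2]{KMras}. Finally, the formula $s^\sharp(L)=2g(\Sigma)-m_+(\Sigma)-m_-(\Sigma)$ holds for a connected embedded cobordism $\Sigma:U\to L$ of any genus \cite[Section 3.2]{Gong}.

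\subsection{Basic classes and knot traces}

Write $D_{Z,w}(z)\in I^\sharp(\partial Z,w)$ for the non-singular invariant of $Z$ with the $\mu$-classes of a monomial $z$ in $H_*(Z;\cc)$ inserted. The point class acts by $2$, and a class in $H_2(Z)$ has degree $2$ modulo $4$. When $b_1(Z)=0$, Baldwin and Sivek \cite[Theorems 1.16 and 5.1]{BS2} prove that
\begin{equation}\label{eq_structure}
D_{Z,w}(e^h)=e^{h\cdot h/2}\sum_{\kappa:H_2(Z)\to\zz}D_{Z,w;\kappa}\,e^{\kappa(h)},\qquad h\in H_2(Z).
\end{equation}
The sum is finite, and $\kappa$ is a \emph{basic class} if $D_{Z,w;\kappa}\ne0$. They also prove the following.

\begin{enumerate}
\item[(B1)] A basic class satisfies $\kappa(h)\equiv h\cdot h \pmod 2$. If $S$ is a connected surface of genus $g\geq1$ with $S\cdot S>0$, then $|\kappa(S)|+S\cdot S\le2g-2$.
\item[(B2)] The manifold $B^4\#\cpbar$ has two basic classes, with $\kappa(e)=\pm1$ on the exceptional sphere $e$. Their coefficients are both $\frac12$ if $w$ is trivial, and are $\mp\frac12$ if $w$ is dual to $e$.
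\end{enumerate}

Let $X_n(K)$ be $B^4$ with an $n$-framed 2-handle attached along $K$. For $\epsilon\in\{0,1\}$, let $w_\epsilon$ be the line bundle of degree $\epsilon$ on $X_n(K)$. Besides \eqref{eq_dim}, we need two facts about $\nu^\sharp$.

\begin{enumerate}
\item[(B3)] The invariant $\nu^\sharp$ changes sign under mirroring \cite{BS1}, and is zero or odd \cite[Theorem 1.2]{BS3}. If $\nu^\sharp(K)=0$, then the dimensions of $I^\sharp(S^3_0(K),w_0)$ and $I^\sharp(S^3_0(K),w_1)$ are $r_0(K)$ and $r_0(K)+2$ in some order \cite[Corollary 6.2]{BS3}.
\item[(B4)] If $\nu^\sharp(K)>0$, then $(X_0(K),w_1)$ has exactly $\nu^\sharp(K)$ basic classes. Their values on a generator of $H_2$ are even integers of absolute value at most $2g(K)-2$, and their coefficients are linearly independent \cite[Section 3, Proposition 4.3 and its proof]{BS3}. The torus knots $T_{2,3}$ and $T_{2,5}$ have $\nu^\sharp=1$ and $\nu^\sharp=3$ respectively \cite{BS1}.
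\end{enumerate}

The next lemma rephrases these results in the form we will use.

\begin{lemma}\label{lemma_trace}
Let $\nu=\nu^\sharp(K)$, and define
\[\big(a_0(K),a_1(K)\big)=\begin{cases}
\left(\frac{\nu-1}{2},\frac{\nu-1}{2}\right)&\text{if $\nu$ is odd,}\\
(0,-1)&\text{if $\nu=0$ and $K$ is W-shaped,}\\
(-1,0)&\text{if $\nu=0$ and $K$ is V-shaped.}
\end{cases}\]
Then $D_{X_{2k}(K),w_\epsilon}(1)\ne0$ for all $k\le a_\epsilon(K)$.
\end{lemma}

\begin{proof}
Put $n=2k$. For either value of $\epsilon$ there are exact triangles
\begin{align*}
\cdots\to I^\sharp(S^3)&\to I^\sharp(S^3_{n-1}(K))\to I^\sharp(S^3_n(K),w_\epsilon)\to\cdots,\\
\cdots\to I^\sharp(S^3)&\to I^\sharp(S^3_n(K),w_\epsilon)\to I^\sharp(S^3_{n+1}(K))\to\cdots;
\end{align*}
see \cite[Section 7.5]{Sca} and \cite[(3.1)]{BS3}. In the second triangle, the map out of $I^\sharp(S^3)$ is induced by $X_n(K)$ with some line bundle. Since $n$ is even, restriction to the boundary is injective on $H^2(X_n(K);\zz/2)$, so this bundle agrees with $w_\epsilon$ modulo $2$.

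Let $d_{n-1},d_n,d_{n+1}$ be the dimensions of the groups of the three surgeries. As $I^\sharp(S^3)=\cc$, consecutive dimensions differ by one, and $D_{X_n(K),w_\epsilon}(1)\neq0$ exactly when $d_n=d_{n+1}+1$. If $n<\nu$, then \eqref{eq_dim} gives $d_{n-1}=d_{n+1}+2$, which forces this equality. The only other case is $n=\nu=0$ with $a_\epsilon(K)=0$. There $d_0=r_0(K)+2$ by (B3), and $d_1=r_0(K)+1$.
\end{proof}

\subsection{A surface times a circle}

For $g\ge1$, let $N_g=D^2\times\Sigma_g$, with $w$ of degree one on $\Sigma_g$. Let $V_g$ be the ordinary $\zz/8$-graded instanton homology of $(\partial N_g,w)$ over $\cc$, and let $1_g\in V_g$ be the relative invariant of $N_g$.

There is an involution of $V_g$ of degree $4$ that commutes with the $\mu$-classes. Call its eigenspaces $V_g^\pm$. Mu\~noz \cite{Mun} proved that $V_g^+$ is generated, under the action of the $\mu$-classes of $H_*(\Sigma_g)$, by the projection of $1_g$. He also proved that the simultaneous eigenvalues of $(\mu(\Sigma_g),\mu(\pt))$ on $V_g^+$ are
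\[\big(\pm2k\,i^{k+1},\,2(-1)^{k+1}\big),\qquad 0\le k\le g-1.\]
See \cite[Section 7]{KMsut} for the relation between his ring and $V_g$.

\begin{lemma}\label{lemma_munoz}
The element $1_g$ generates $V_g$ under the action of the $\mu$-classes of $H_*(\Sigma_g)$. When $g=1$, the class $\mu(\pt)$ suffices.
\end{lemma}

\begin{proof}
Grade $V_g$ so that $1_g$ has degree $0$, and consider the automorphism that multiplies degree $d$ by $e^{\pi id/4}$. It fixes $1_g$, exchanges $V_g^+$ and $V_g^-$, and conjugates each $\mu$-class to a multiple of itself. The multiples are $\pm i$ for $\mu(\Sigma_g)$ and $-1$ for $\mu(\pt)$. So $V_g^-$ is also generated by the projection of $1_g$, and its eigenvalues are $(\pm2k\,i^k,2(-1)^k)$. The two sets of eigenvalues are disjoint. Hence the projections onto $V_g^\pm$ are polynomials in $\mu(\Sigma_g)$ and $\mu(\pt)$, which proves the first statement. The group $V_1$ is supported in two degrees that differ by $4$, so the other $\mu$-classes act on it by zero.
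\end{proof}

\section{Constructing an invariant of closed surfaces}

\subsection{Definition and products}

We embed $A$ in $\cc[t^{\pm1}]$ by $u=t^2$ and $x=t-t^{-1}$. The two homogeneous summands $R$ and $Rx$ of $A$ then consist of its even and its odd functions of $t$. Note that the relation $\sim$ does not allow multiplication by $t$. Let
\[B=\cc[t^{\pm1},(1-t^2)^{-1}].\]

By a \emph{triple} $P=(Z,w,S)$ we mean a 4-manifold $Z$ with connected non-empty boundary, a line bundle $w$, and a closed connected surface $S$ in the interior of $Z$. As part of the data, we push a finger from $S$ along an arc to $\partial Z$ and cut off its tip. The result is a surface $S^\circ$ whose boundary is a standard unknot $U$ next to the base point.

\begin{defn}
For a triple $P$ in which $S$ has genus $g$, let
\[\Phi(P)=\psi^\sharp(Z,S^\circ,w)\in I^\sharp(\partial Z,w)\otimes A,\qquad \Psi(P)=x^{-g}\Phi(P)\in I^\sharp(\partial Z,w)\otimes B.\]
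If $b_1(Z)=0$, let $D_j(P)$ be the sum of the $D_{Z,w;\kappa}$ with $\kappa(S)=j$.
\end{defn}

Here we have used (I3) to identify $I^\sharp(\partial Z,U,w;\Gamma)$ with $I^\sharp(\partial Z,w)\otimes A$. Write
\[\Phi(P)=\Phi_-(P)+\Phi_+(P)\,x,\qquad \Phi_\pm(P)\in I^\sharp(\partial Z,w)\otimes R.\]
Capping off $U$ with a disk, or with a punctured torus, and applying (I4) gives
\begin{equation}\label{eq_closed}
\Phi_+(P)\sim\psi^\sharp(Z,S,w),\qquad\Phi_-(P)\sim\psi^\sharp(Z,S\#T^2,w),
\end{equation}
where $S\#T^2$ is $S$ with a trivial handle added.

The \emph{product} $PP'$ of two triples is obtained by taking the boundary connected sum at the base points and merging the two unknots with a standard band. The genus, the self-intersection and the number $w\cdot S$ are additive. By (I3), (I4) and \eqref{eq_structure},
\begin{equation}\label{eq_product}
\Psi(PP')\sim\Psi(P)\Psi(P'),\qquad D_j(PP')=c\sum_{a+b=j}D_a(P)\otimes D_b(P'),
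\end{equation}
with $c\in\cc^\times$ independent of $j$. In the first formula we tensor the Floer classes and multiply the coefficients in $B$.

Adding a trivial handle to $S$ is the same as multiplying by the triple given by a standard torus in $B^4$. That triple has $\Phi\sim 2x$. So this operation, which we call \emph{stabilisation}, changes neither $\Psi(P)$, up to $\sim$, nor the $D_j(P)$.

\subsection{Surfaces with trivial normal bundle}

We call a triple \emph{balanced} if $b_1(Z)=0$, $S\cdot S=0$ and $w\cdot S$ is odd. By (B1), a balanced triple has $D_j=0$ for odd $j$.

\begin{propn}\label{propn_universal}
For each $g\ge1$ there are elements $c_{g,k}\in B$, for $k\in\zz$, such that every balanced triple $P$ of genus $g$ satisfies
\[\Psi(P)\sim\sum_kD_{2k}(P)\,c_{g,k}.\]
\end{propn}

\begin{proof}
First consider the triple $(N_g,w,\{0\}\times\Sigma_g)$, with the finger running along a radius of $D^2$. Write $\Phi(N_g)$ for its invariant. Joining $\partial N_g$ by a 1-handle to a 3-sphere containing the Hopf link gives a map
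\[\iota:V_g\to I^\sharp(\partial N_g,w).\]
Since $w$ is odd on $\Sigma_g\subset\partial N_g$, a closed surface in $N_g$ has a singular instanton invariant in $V_g\otimes R$, defined without the Hopf link. By (I1), $\iota$ takes it to the invariant $\psi^\sharp$ of the same surface. So \eqref{eq_closed} shows that $\Phi_\pm(N_g)\in\iota(V_g)\otimes R$. In the same way, $\iota(\mu(z)1_g)=D_{N_g,w}(z)$. By Lemma \ref{lemma_munoz}, we can therefore write
\begin{equation}\label{eq_model}
\Phi(N_g)=\sum_iD_{N_g,w}(z_i)\otimes\alpha_i
\end{equation}
for some monomials $z_i$ in $H_*(\Sigma_g)$ and some $\alpha_i\in A$. We fix one such expression.

Now let $P=(Z,w,S)$ be balanced of genus $g$. Identify a tubular neighbourhood of $S$ with $N_g$, matching up the fingers. The line bundles agree up to a square. Let $W$ be the closure of $Z\setminus N_g$. The surface $S^\circ\cap W$ is a thin tube, and we choose the framed arc in $W$ to run alongside it. By (I3), this cobordism induces $\psi^\sharp(W,\emptyset,w)\otimes\mathrm{id}_A$. Applying it to \eqref{eq_model} gives
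\begin{equation}\label{eq_glued}
\Phi(P)\sim\sum_iD_{Z,w}(z_i)\otimes\alpha_i.
\end{equation}
Since $b_1(Z)=0$, the monomials that involve $H_1(\Sigma_g)$ contribute zero. Since $S\cdot S=0$, formula \eqref{eq_structure} gives
\[D_{Z,w}(S^a\,\pt^b)=\sum_k(2k)^a\,2^b\,D_{2k}(P).\]
Substituting this into \eqref{eq_glued} and dividing by $x^g$ proves the proposition.
\end{proof}

\section{Computation of $\Phi$}

In this section we prove Theorem \ref{thm_formula}. We will use six triples. The first three are
\[P_1=(X_0(T_{2,3}),w_1,S),\qquad P_2=(X_0(T_{2,5}),w_1,S),\qquad Q=(X_2(T_{2,5}),w_1,S),\]
where $S$ is in each case a minimal genus Seifert surface capped off with the core of the handle. The triples $P_1$ and $P_2$ are balanced, of genus $1$ and $2$. By (B4), $D_j(P_1)\ne0$ exactly for $j=0$. Likewise $D_j(P_2)\neq0$ exactly for $j=0,\pm2$, and these three vectors are linearly independent. By Lemma \ref{lemma_trace} and (B1), $D_j(Q)\ne0$ exactly for $j=0$.

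The other three triples lie in $B^4\#\cpbar$. Let $E_+$ and $E_-$ be given by the exceptional sphere $e$, with $w$ trivial and $w$ dual to $e$ respectively. For the last one, apply a positive twist move to the standard sphere in $B^4$ and blow up the double point. This gives a triple $C$, with $w$ trivial, whose surface is an embedded sphere in the class $\pm2e$. By (I5) and (B2),
\begin{equation}\label{eq_conic}
\Psi(C)\sim1-t^4,\qquad D_{\pm2}(C)=\tfrac12,
\end{equation}
and the other $D_j(C)$ vanish.

\subsection{The torus}

\begin{lemma}\label{lemma_torus}
For every $g\ge1$ we have $c_{g,0}\sim t$.
\end{lemma}

\begin{proof}
Write $P_1=(Z,w,S)$ and $y=D_0(P_1)=D_{Z,w}(1)\neq0$. By the second part of Lemma \ref{lemma_munoz}, equations \eqref{eq_model} and \eqref{eq_glued} may be taken to read
\[\Phi(N_1)=D_{N_1,w}(1)\otimes\alpha,\qquad\Phi(P_1)\sim y\otimes\alpha\]
for a single $\alpha\in A$.

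We first show that $\alpha\ne0$. In a tubular neighbourhood $D^2\times S$, consider the genus two handlebody
\[M=[0,1]\times(S\setminus\text{an open disk}),\]
where $[0,1]$ is a radius of $D^2$. Let $N_1$ be the neighbourhood of radius $\frac12$, and let $F$ be $\partial M$ with one trivial handle added outside $N_1$. The intersection $F\cap N_1$ is the punctured copy of $S$ together with a radial tube. This is the surface that defines $\Phi(N_1)$. So $\psi^\sharp(Z,F,w)$ is the image of $\Phi(N_1)$ under a cobordism map.

On the other hand, $M$ can be shrunk to a neighbourhood of a graph, and $Z$ is simply connected. So $F$ can be isotoped into a ball, where it is homotopic to the standard surface of genus three. By (I3)--(I5), and because $(2x)^3=8\lambda^2x$, we get $\psi^\sharp(Z,F,w)\sim\lambda^2y\ne0$. Hence $\alpha\ne0$.

Next, $\Phi_+(P_1)\sim\psi^\sharp(Z,S,w)$ is an $R$-multiple of $y$. By (I2), its degree differs from that of $y$ by $2$, since $\chi(S)=0$ and $w\cdot S$ is odd. So it vanishes, which means that $\alpha\in R$.

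Stabilising $P_1$ and applying Proposition \ref{propn_universal} gives $c_{g,0}\sim\alpha/x$ for every $g\geq 1$. The cube $P_1^3$ is balanced of genus three, so \eqref{eq_product} also gives $c_{3,0}\sim(\alpha/x)^3$. Therefore $\alpha^2\sim x^2\sim(u-1)^2$. Unique factorisation in $R$ gives $\alpha\sim u-1=tx$, and so $c_{g,0}\sim t$.
\end{proof}

\subsection{Balanced triples}

\begin{lemma}\label{lemma_rho}
There is a unit $\rho\in B$ such that every balanced triple $P$ satisfies
\begin{equation}\label{eq_balanced}
\Psi(P)\sim t\sum_kD_{2k}(P)\,\rho^k.
\end{equation}
\end{lemma}

\begin{proof}
Put $y_k=D_{2k}(P_2)$ for $k\in\{-1,0,1\}$. By Proposition \ref{propn_universal} and Lemma \ref{lemma_torus}, there are $\rho,\rho'\in B$ with
\[\Psi(P_2)\sim t\,(y_{-1}\rho'+y_0+y_1\rho).\]
For odd $m\ge3$, the triple $P_2^m$ is balanced of genus $2m$. We compute $\Psi(P_2^m)$ once from \eqref{eq_product} and once from Proposition \ref{propn_universal}, and compare the coefficients of the linearly independent vectors $y_{k_1}\otimes\dots\otimes y_{k_m}$. Since $t^m\sim t$, we find a single unit $\eta_m\in R$ such that
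\[c_{2m,\,a-b}=\eta_m\,t\,\rho^a(\rho')^b\qquad\text{for all }a,b\ge0\text{ with }a+b\le m.\]
Comparing $a=b=0$ with $a=b=1$ shows that $\rho\rho'=1$. Thus $c_{2m,k}=\eta_mt\rho^k$ for $|k|\le m$.

Given a balanced $P$, choose $m$ so large that $P$ has genus at most $2m$ and $D_{2k}(P)=0$ for $|k|>m$. Stabilise $P$ to genus $2m$ and apply Proposition \ref{propn_universal}.
\end{proof}

\begin{lemma}\label{lemma_value}
We have $\rho=\pm r^{\pm1}$, where $r=(1+t)/(1-t)$.
\end{lemma}

\begin{proof}
Write $P_2=(Z,w,S)$ and keep the notation $y_k$. By \eqref{eq_structure},
\[D_{Z,w}(1)=y_{-1}+y_0+y_1,\qquad D_{Z,w}(S)=2(y_1-y_{-1}),\qquad D_{Z,w}(S^2)=4(y_1+y_{-1}).\]
So $y_0$ and $y_1+y_{-1}$ are homogeneous of the same degree, and the degree of $y_1-y_{-1}$ differs from theirs by $2$. By (I2), the element
\[\Phi(P_2)\sim tx^2\left(y_0+(y_1+y_{-1})\frac{\rho+\rho^{-1}}2+(y_1-y_{-1})\frac{\rho-\rho^{-1}}2\right)\]
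is homogeneous. Hence $\rho+\rho^{-1}$ is an even function of $t$ and $\rho-\rho^{-1}$ is an odd one. In other words, $\rho(t)\rho(-t)=1$. As a unit of $B$, $\rho$ has the form $ct^m(1+t)^a(1-t)^b$. The relation forces $m=0$, $b=-a$ and $c^2=1$. So $\rho=\pm r^a$, and it remains to show that $|a|=1$.

The triples $Q^2P_1C$ and $Q^2P_1E_\pm^4$ are balanced. Put $v=D_0(Q^2P_1)\ne0$ and $h_\pm=\Psi(E_\pm)$. Since $e$ is a sphere, $h_\pm\in A$. From \eqref{eq_product}, \eqref{eq_conic}, \eqref{eq_balanced} and (B2), we obtain
\begin{align*}
\Psi(Q^2P_1)\,(1-t^4)&\sim tv\,(\rho+\rho^{-1}),\\
\Psi(Q^2P_1)\,h_\pm^4&\sim tv\,(\rho\pm2+\rho^{-1})^2.
\end{align*}
Eliminating $\Psi(Q^2P_1)$ gives
\begin{equation}\label{eq_key}
(\rho+\rho^{-1})\,h_\pm^4\sim(1-t^4)\,(\rho\pm2+\rho^{-1})^2.
\end{equation}

If $a=0$, then $\rho=\pm1$, and one choice of sign in \eqref{eq_key} gives $h_\pm^4\sim1-t^4$. This is impossible, because $1-t^4$ has simple zeros. So $a\ne0$. The M\"obius transformation $r$ permutes $\cc\setminus\{0,\pm1\}$, so $\rho^2=r^{2a}$ takes the value $-1$ at exactly $2|a|$ points of this set. At each of them $\rho+\rho^{-1}=0$, and \eqref{eq_key} implies that $t^4=1$. The only such points are $t=\pm i$. Hence $|a|=1$.
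\end{proof}

The substitutions $t\mapsto-t$ and $t\mapsto t^{-1}$ take $r$ to $r^{-1}$ and to $-r$ respectively. They permute the four embeddings in Theorem \ref{thm_formula}. They preserve the subrings $R$ and $A$, and they preserve $t$, $x$ and $1-t^4$ up to $\sim$. From now on we use the embedding for which
\[\rho=\frac{1+t}{1-t}.\]

\subsection{Arbitrary triples}

For a triple $P$ with $b_1(Z)=0$ and $S\cdot S=n$, set
\[\mathcal D(P)=t^{\,w\cdot S}\sum_jD_j(P)\,(1-t)^{-(n+j)/2}(1+t)^{-(n-j)/2}.\]
The exponents are integers by (B1). Since $x\sim t(1-t)(1+t)$, Theorem \ref{thm_formula} can be restated as follows.

\begin{thm}
Every triple $P$ with $b_1(Z)=0$ satisfies $\Psi(P)\sim\mathcal D(P)$.
\end{thm}

\begin{proof}
Call $P$ \emph{good} if the conclusion holds. Balanced triples are good by \eqref{eq_balanced}. By \eqref{eq_product}, both $\Psi$ and $\mathcal D$ are multiplicative, so products of good triples are good. Moreover, if $P'$ and $PP'$ are good and $\mathcal D(P')\ne0$, then $P$ is good, because a non-zero tensor factor can be cancelled over the field $\cc(t)$.

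We have $\rho+\rho^{-1}=2(1+t^2)/(1-t^2)$ and $\rho+2+\rho^{-1}=4/(1-t^2)$. So \eqref{eq_key} says that $h_+^4\sim1$, and $h_+$ is a monomial in $t$. Every element of $A$ takes the same value at $t=1$ and at $t=-1$. Thus the monomial has even degree, and $h_+\sim1$. Since
\[\mathcal D(E_+)=\tfrac12(1+t)+\tfrac12(1-t)=1,\]
the triple $E_+$ is good. The triple $QE_+^2$ is balanced, so $Q$ is good too.

Now $Q$, $E_+$ and $P_1$ are all good and have $\mathcal D\ne0$. Their self-intersections are $2$, $-1$ and $0$, and $P_1$ has $w\cdot S$ odd. So for any $P$ with $b_1(Z)=0$, there are $a,b,c\ge0$ such that $PQ^aE_+^bP_1^c$ is balanced. Cancelling shows that $P$ is good.
\end{proof}

\section{Cobordism inequalities}

\subsection{The adjunction inequality}

Let $Z=B^4\cup W$, $L$ and $F$ be as in Theorem \ref{thm_adj}. Choose a cobordism $\Sigma:U\to L$ as in Definition \ref{defn_s}, and fill in $U$ with a disk to get a surface in $B^4$. Its union with $F$ is a closed connected surface $S$, with
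\begin{equation}\label{eq_genus}
[S]=[F],\qquad 2g(S)=2g(\Sigma)+l-\chi(F).
\end{equation}
Let $P=(Z,w,S)$.

\begin{lemma}\label{lemma_order}
We have $\ord_{u=1}\Phi_\pm(P)\ge g(\Sigma)-s^\sharp_\pm(L)$.
\end{lemma}

\begin{proof}
The surface $S\#T^2$ is obtained by filling in $U$ with a punctured torus instead of a disk. So \eqref{eq_closed}, (I1) and (I4) give
\[\Phi_\pm(P)\sim\psi^\sharp(W,F,w)\big(\psi^\sharp(\Sigma)(u_\pm)\big).\]
After completion, the target of $\psi^\sharp(W,F,w)$ is the free module $I^\sharp(\partial Z,w)\otimes\cc[[\lambda]]$. The map therefore factors through $I'(L)$, and $\Phi_\pm(P)$ is divisible by $\lambda^{m_\pm(\Sigma)}$.
\end{proof}

Distinct basic classes may take the same value on $S$, and their coefficients may then cancel in $D_j(P)$. We deal with this by inserting $\mu$-classes.

\begin{lemma}\label{lemma_insert}
Let $z$ be a polynomial in classes of $H_2(Z)$ that are orthogonal to $[S]$. Let $\Phi(P;z)$ be the invariant with $\mu(z)$ inserted, and define $D_j(P;z)$ by
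\[D_{Z,w}(z\,e^{\theta S})=e^{\theta^2S\cdot S/2}\sum_jD_j(P;z)\,e^{j\theta}.\]
Then Theorem \ref{thm_formula} and Lemma \ref{lemma_order} hold for $\Phi(P;z)$, with $D_j(P;z)$ in place of the total coefficient $D_j(P)$ of the classes with $\kappa(S)=j$. For each basic class $\kappa$, one can choose $z$ so that $D_{\kappa(S)}(P;z)\ne0$.
\end{lemma}

\begin{proof}
Since $S$ is connected, classes orthogonal to $[S]$ are represented by surfaces disjoint from $S^\circ$, and their $\mu$-classes are defined as in the non-singular case. In the proof of Proposition \ref{propn_universal} these surfaces lie in the complement of $N_g$. So that proposition holds with insertions, and with the same $c_{g,k}$. The deduction of Theorem \ref{thm_formula} from the values of the $c_{g,k}$ uses only stabilisation and products with $Q$, $E_+$ and $P_1$. It therefore goes through unchanged.

For Lemma \ref{lemma_order}, recall that $\mu(h)$ is the slant product of $h$ with $-\frac14p_1$ of the universal orbifold adjoint bundle, and depends only on $h\in H_2(Z)$. As $H_2(W)\to H_2(Z)$ is onto, all the insertions can be made in $W$, and the same proof applies.

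Finally, apply \eqref{eq_structure} to $\theta S+h$ with $h\cdot S=0$. This gives
\[D_j(P;e^h)=e^{h\cdot h/2}\sum_{\kappa(S)=j}D_{Z,w;\kappa}\,e^{\kappa(h)}.\]
Suppose that $S\cdot S\neq0$. Then $S$ and its orthogonal complement span $H_2(Z;\qq)$, so the exponentials in this sum are distinct functions of $h$. If some basic class has $\kappa(S)=j$, the sum is therefore non-zero for some $h$, and we can take $z$ to be a power of $h$. We will only use the last assertion of the lemma when $S\cdot S\neq0$, and we make it only in that case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_adj}]
We may assume that $[F]\cdot[F]\ne0$. Otherwise, blow up $W$ and tube $F$ to the exceptional sphere. By (B2) and (I3), $\kappa$ extends to basic classes taking either value $\pm1$ on $e$. For one of them, $[F]\cdot[F]+|\kappa([F])|$ is unchanged.

By Lemma \ref{lemma_insert}, choose $z$ with $D_{\kappa(S)}(P;z)\ne0$. In the formula for $\Phi(P;z)$, the terms with different $j$ vanish to different orders at $t=1$, and likewise at $t=-1$. So at one of these two points, $\Phi(P;z)$ vanishes to order at most
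\[g(S)-\tfrac12\big(S\cdot S+|\kappa(S)|\big).\]
On the other hand, $u-1$ and $x$ have simple zeros at $t=\pm1$. By Lemmas \ref{lemma_order} and \ref{lemma_insert}, $\Phi(P;z)=\Phi_-(P;z)+\Phi_+(P;z)\,x$ vanishes at both points to order at least
\[g(\Sigma)-\max\{s^\sharp_-(L),\,s^\sharp_+(L)-1\}.\]
Comparing the two bounds and using \eqref{eq_genus} gives the first inequality. The second follows from \eqref{eq_gong}.
\end{proof}

\subsection{Cobordisms in blow-ups of the cylinder}

\begin{proof}[Proof of Theorem \ref{thm_cob}]
Choose a closed connected surface $S\subset B^4\#k\cpbar$ of even genus $g$ in the class $\sum d_ie_i$, and take $w$ to be trivial. Put $b=\frac12\sum|d_i|(|d_i|-1)$. By Theorem \ref{thm_formula}, (B2) and (I3), the invariant of this triple is
\[\Phi\sim(1-t^2)^{g+b}\prod_i\big((1+t)^{|d_i|}+(1-t)^{|d_i|}\big).\]
Each factor in the product is an even polynomial that does not vanish at $t=1$. So $\Phi$ is an element of $R$ that vanishes to order exactly $g+b$ at $u=1$.

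Choose connected embedded cobordisms $\Sigma_i:U\to L_i$ in the cylinder. By adding trivial handles, arrange that $g(F\circ\Sigma_1)=g(\Sigma_2)+g$. Let $\Sigma_2'$ be the cobordism that first merges $U$ with $\partial S^\circ$ and then follows $\Sigma_2$. By (I3) and (I4), it induces the map $\Phi\cdot\psi^\sharp(\Sigma_2)$.

The connected surfaces $F\circ\Sigma_1$ and $\Sigma_2'$ have the same genus, boundary and homology class. They lie in the complement of the framed arc, which is simply connected and has second homology spanned by the $e_i$. So they are homotopic relative to the boundary, and by (I5) they induce the same map to $I'(L_2)$. It follows that
\[m_\pm(\Sigma_2)+g+b\ge m_\pm(\Sigma_1).\]
Adding these two inequalities gives
\[s^\sharp(L_2)-s^\sharp(L_1)\le2g(F\circ\Sigma_1)-2g(\Sigma_1)+2b=-\chi(F)+l_1-l_2+2b.\qedhere\]
\end{proof}

\section{Computation of $s^\sharp_\pm$ for knots}

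We now apply Lemma \ref{lemma_order} to knot traces. Their second homology is generated by $S$, so no insertions are needed.

\begin{propn}\label{propn_bound}
Suppose that $D_{X_{2k}(K),w_\epsilon}(1)\ne0$. If $\epsilon=0$, then $s^\sharp_-(K)\ge k$. If $\epsilon=1$, then $s^\sharp_+(K)\ge k+1$.
\end{propn}

\begin{proof}
In Lemma \ref{lemma_order}, take $Z=X_{2k}(K)$ and let $F$ be the core of the handle. Then $S\cdot S=2k$, and $g=g(S)=g(\Sigma)$ is even. By hypothesis some $D_j(P)$ is non-zero, and by (B1) any such $j$ is even. Theorem \ref{thm_formula} gives
\[\Phi(P)\sim t^\epsilon(u-1)^{g-k}\sum_iD_{2i}(P)\left(\frac{1+t}{1-t}\right)^i.\]

Suppose first that $D_{2i}(P)\ne0$ for some $i\ne0$. The terms of the sum have distinct orders at $t=1$, and also at $t=-1$. So at one of these points $\Phi(P)$ vanishes to order at most $g-k-1$. By Lemma \ref{lemma_order}, $\Phi(P)=\Phi_-(P)+\Phi_+(P)\,x$ vanishes at both points to order at least $g-\max\{s^\sharp_-(K),s^\sharp_+(K)-1\}$. Hence either $s^\sharp_-(K)\ge k+1$ or $s^\sharp_+(K)\ge k+2$. In each case, \eqref{eq_gong} gives both $s^\sharp_-(K)\ge k$ and $s^\sharp_+(K)\ge k+1$.

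Otherwise $\Phi(P)\sim t^\epsilon(u-1)^{g-k}D_0(P)$, with $D_0(P)\ne0$. If $\epsilon=0$, this says that
\[\Phi_-(P)\sim(u-1)^{g-k}D_0(P).\]
If $\epsilon=1$, then because $t(u-1)\sim x$, it says that
\[\Phi_+(P)\sim(u-1)^{g-k-1}D_0(P).\]
In both cases Lemma \ref{lemma_order} gives the required bound.
\end{proof}

In the notation of Lemma \ref{lemma_trace}, Theorem \ref{thm_main} takes the following form.

\begin{thm}
For every knot $K$, we have $s^\sharp_-(K)=a_0(K)$, $s^\sharp_+(K)=a_1(K)+1$ and $s^\sharp(K)=\nu^\sharp(K)$.
\end{thm}

\begin{proof}
Lemma \ref{lemma_trace} and Proposition \ref{propn_bound} give
\begin{equation}\label{eq_final}
s^\sharp_-(K)\ge a_0(K),\qquad s^\sharp_+(K)\ge a_1(K)+1.
\end{equation}
In all three cases of Lemma \ref{lemma_trace}, $a_0(K)+a_1(K)+1=\nu^\sharp(K)$. So $s^\sharp(K)\ge\nu^\sharp(K)$ for every knot. Both invariants change sign under mirroring, so they are equal. Both inequalities in \eqref{eq_final} must then be equalities.
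\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_conj}]
Since $\tilde s$ is additive and $|s^\sharp-2\tilde s|\le1$,
\[\tilde s(K)=\lim_{N\to\infty}\frac{s^\sharp(\#^NK)}{2N}=\lim_{N\to\infty}\frac{\nu^\sharp(\#^NK)}{2N}=\tau^\sharp(K).\]
It follows that $\tilde\varepsilon=2\tilde s-s^\sharp=2\tau^\sharp-\nu^\sharp=\varepsilon^\sharp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_ras}]
Let $J$ be the $2$-twisted, positively clasped Whitehead double of $T_{2,3}$. Hedden and Ording \cite{HO} showed that $s(J)=2$. By \cite{GLW}, $\tau^\sharp$ equals the sutured instanton invariant $\tau_I$. Li and Ye \cite[Section 7]{LY} showed that $\tau_I$ vanishes on the $m$-twisted, positively clasped double of a knot $K'$ whenever $m\ge2\tau_I(K')$. As $\tau_I(T_{2,3})=1$, we get $\tilde s(J)=\tau^\sharp(J)=0$. Both $s$ and $\tilde s$ are additive. So $K=\#^NJ$ has $s(K)=2N$ and $|s^\sharp(K)|=|\tilde\varepsilon(K)|\le1$.
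\end{proof}

\end{document}
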